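\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{itheorem}[intro]{Theorem}
\newtheorem{icorollary}[intro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Gal}{Gal}
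\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Toric Fibrations Annihilate Cohomology above Degree Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth complex variety is the base of a fibration with toric general fiber that kills all of its mod $m$ cohomology in degrees at least three. The bound is sharp, even among rationally connected fibrations. Similarly, every cycle of codimension at least two becomes divisible by $m$ on such a fibration. It follows that the Hodge conjecture is equivalent to the integral Hodge conjecture up to rationally connected fibrations. We also determine which integral weights can be destroyed in the fibers, complementing Burke's rigidity theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent{\bf Cohomology.}
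We work with quasi-projective varieties over $\C$. An \emph{RC cover} of a smooth connected variety $X$ is a surjective projective morphism $f:Y\to X$, with $Y$ smooth and connected, whose general fiber is rationally connected. Such a map loses remarkably little information. It is injective on rational cohomology, it satisfies $Rf_*\cO_Y\simeq\cO_X$ \cite{Ko1}, and it has a section over every smooth curve mapping to $X$ \cite{GHS,GHMS}.

Burke \cite{Bu} calls a functor \emph{RC-invariant} if it inverts RC covers. He proves that the extension of such a functor to singular varieties takes the same value on a closed subvariety $Z\subset X$ and on $f^{-1}(Z)$. Here is what this gives for the fundamental group and for cohomology in degrees zero and one.

\begin{itheorem}[\cite{Bu}]\label{burke}
Let $f:Y\to X$ be an RC cover.
\begin{enumerate}
\item Every fiber of $f$ is connected and simply connected.
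\item If $X$ is projective and $Z\subset X$ is closed, then $f^*$ identifies the rows $E_2^{\bullet,0}$ and $E_2^{\bullet,1}$ of the weight spectral sequences of $Z$ and $f^{-1}(Z)$, with coefficients in $\Z$ or $\Z/m$.
\end{enumerate}
\end{itheorem}

The row $E_2^{\bullet,0}$ is the cohomology of the dual complex. Cohomology in degree at least two is not RC-invariant, for the simple reason that blow-ups create new classes. The real question is whether the classes already present on $X$ persist. They do so rationally. Our main theorem says that with finite coefficients they persist exactly up to degree two.

We call an RC cover a \emph{toric cover} if its generic fiber is birational to a torsor under a torus over $\C(X)$. The general fiber is then rational, and on a suitable model it is a smooth projective toric variety.

\begin{itheorem}\label{main}
Let $X$ be a smooth connected variety and let $m\geq1$.
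\begin{enumerate}
\item There is a toric cover $f:Y\to X$ such that
\[
f^*:H^i(X,\Z/m)\longrightarrow H^i(Y,\Z/m)
\]
is zero for every $i\geq3$, and takes values in divisor classes for $i=2$.
\item For every RC cover, $f^*$ is bijective for $i\leq1$ and injective for $i=2$.
\end{enumerate}
\end{itheorem}

Part (2) is immediate from Theorem \ref{burke}; the content is in part (1). It applies to all classes, including those that are not supported on any divisor. In particular, every integral class of degree at least three becomes divisible by $m$, and every class in $H^j_{\text{\'et}}(X,\Gm)$ with $j\geq2$ is split by a toric cover.

Dually, the map $H_i(Y,\Z/m)\to H_i(X,\Z/m)$ vanishes for $i\geq3$. So the Graber--Harris--Starr theorem fails in a strong form above dimension one.

\begin{icorollary}\label{sections}
Let $X$ be a smooth connected projective variety and let $m\geq1$. There is a toric cover of $X$ that has no rational section over any irreducible subvariety of dimension at least two whose class in $H_*(X,\Z/m)$ is nonzero.
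\end{icorollary}

Two earlier results are close to Theorem \ref{main}. Bhatt \cite{Bh} annihilates cohomology with finite coefficients by \emph{finite} covers. These change the fundamental group and the coherent cohomology, both of which RC covers preserve. On the other hand, it is classical that Galois cohomology classes of degree at least two die in suitable function fields, as in Merkurjev's towers \cite{Me}. That only says that a class becomes supported on a divisor. Theorem \ref{main} gives vanishing on all of $Y$, and it uses a single torsor.

The proof has two steps. We first embed $\overline{\C(X)}^*$ in an acyclic Galois module, using the splitting modules of class field theory \cite{AT}. This produces a torsor on which a given class is a sum of contributions from prime divisors, all controlled by one constructible sheaf on $X$. We then enlarge the torsor so that every prime divisor contributes zero. Here we use a dichotomy for its residue field, which comes from the torsion-freeness of absolute Galois groups.

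\medskip
\noindent{\bf Algebraic cycles.}
The corresponding threshold for cycles is codimension two. We write $H^i_L(X,\Z(q))$ for \'etale motivic, or Lichtenbaum, cohomology.

\begin{itheorem}\label{cycles}
Let $X$ be a smooth connected variety, and let $p\geq2$ and $m,q\geq1$.
\begin{enumerate}
\item Every class in $CH^p(X)$ becomes divisible by $m$ on a toric cover.
\item Every torsion class in $CH^p(X)$ vanishes on an RC cover.
\item Every class in the kernel or the cokernel of $H^i(X,\Z(q))\to H^i_L(X,\Z(q))$ vanishes on an RC cover.
\end{enumerate}
\end{itheorem}

Thus, up to RC covers, the Beilinson--Lichtenbaum comparison holds in all degrees and all positive weights. Part (1) applies, for instance, to the non-divisible cycles on abelian threefolds in \cite{To}.

Theorems \ref{main} and \ref{cycles} together give a form of the integral Hodge conjecture that is no stronger than the rational one.

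\begin{itheorem}\label{hodge}
Let $X$ be a smooth connected projective variety and let $h\in H^{2p}(X,\Z)$. The following are equivalent:
\begin{enumerate}
\item a nonzero multiple of $h$ is algebraic;
\item there is an RC cover $f:Y\to X$ such that $f^*h$ is the class of an integral algebraic cycle.
\end{enumerate}
One can take $f$ to be a composition of two toric covers. In particular, the Hodge conjecture holds for $X$ if and only if every integral Hodge class on $X$ becomes algebraic on an RC cover.
\end{itheorem}

This applies unconditionally to the torsion counterexamples of Atiyah and Hirzebruch \cite{AH} and to the non-torsion counterexamples of Koll\'ar \cite{Ko2}. Rosenschon and Srinivas \cite{RS} obtained an integral reformulation of the Hodge conjecture by replacing Chow groups with Lichtenbaum cohomology. Theorem \ref{hodge} keeps ordinary cycles and changes the variety only in rationally connected directions. It gives no new cases of the rational Hodge conjecture.

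The cover may carry new non-algebraic classes, as Hotchkiss \cite{Ho} found for Severi--Brauer varieties. Proposition \ref{K} shows that this is sometimes unavoidable.

\medskip
\noindent{\bf Integral weights and klt singularities.}
By Theorem \ref{burke}, the rows of weight zero and one are rigid under RC covers. We show that all weights above two can be destroyed.

\begin{itheorem}\label{weights}
Let $X$ be a smooth connected projective variety, $Z\subset X$ a closed subvariety, and $m\geq1$. There is an RC cover $f:Y\to X$ such that
\[
f^*H^i(Z,\Z/m)\subset W_2H^i\big(f^{-1}(Z),\Z/m\big)\qquad\text{for all }i.
\]
\end{itheorem}

Burke deduces from his rigidity theorem that, for a projective variety of klt type, the integral cohomology in degree $i$ has weights at least $\min\{2,i\}$. In particular, $H^2$ is pure. Kummer varieties show that torsion classes of higher degree can have lower weight \cite{BPS}. Because Theorem \ref{main} uses a single torsor, it yields a universal source of impure classes on klt varieties.

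\begin{icorollary}\label{klt}
Let $X$ be a smooth connected projective variety and let $m\geq1$. There is a projective variety $C$ of klt type and a surjection $\pi:C\to X$ such that $\pi^*$ is injective on $H^*(X,\Z/m)$, while $\pi^*H^i(X,\Z/m)$ vanishes on every resolution of $C$ for all $i\geq3$.
\end{icorollary}

\section{Preliminaries}

Throughout, $X$ is a smooth connected variety with function field $F$ and generic point $\eta:\Spec F\to X$. We set $\Pi=\Gal(\overline F/F)$ and $\Lambda=\Z/m$, and we identify $\Lambda$ with $\mu_m$. Cohomology of torsion sheaves is \'etale cohomology unless indicated otherwise. For constant coefficients it agrees with singular cohomology.

\subsection{Torsors under tori}\label{torsors}

We use the standard description of torsors by Galois modules; see \cite{CS}.

\begin{definition}
A \emph{monomial module} is a discrete $\Pi$-module $\cE$ containing $\overline F^*$ such that $\cE/\overline F^*$ is a free abelian group of finite rank.
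\end{definition}

A monomial module defines a torsor $U(\cE)$ under the $F$-torus with character group $\cE/\overline F^*$. Its points over a field $L\supset F$ are the $\Pi$-equivariant homomorphisms
\[
\cE\longrightarrow (L\otimes_F\overline F)^*
\]
that extend the inclusion of $\overline F^*$.

We say that $Y$ \emph{splits} a torsor $U$ if $Y$ is a smooth connected variety with a dominant morphism to $X$ and $U(\C(Y))\neq\emptyset$. Every torsor is split by a toric cover. Indeed, take a smooth projective equivariant compactification \cite{CHS}, extend it over $X$, and resolve singularities. Finitely many torsors can be split at once by taking their product. A composition of toric covers is an RC cover by \cite{GHS}.

An \emph{enlargement} of $\cE$ is a monomial module $\cE'\supset\cE$ with $\cE'/\cE$ torsion-free. Finitely many enlargements lie in a common one, namely their amalgamated sum over $\cE$. Our enlargements will be obtained by solving norm equations.

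\begin{lemma}\label{norm}
Let $H'\subset H\subset\Pi$ be open subgroups and let $t\in\cE^H$. There is an enlargement $\cE'$ and an element $z\in(\cE')^{H'}$ whose norm from $H'$ to $H$ is $t$.
\end{lemma}

\begin{proof}
The map $\Z[\Pi/H]\to\Z[\Pi/H']$ sending a coset to the sum of the cosets inside it is injective with torsion-free cokernel. Push it out along the map $\Z[\Pi/H]\to\cE$ defined by $t$.
\end{proof}

We will use three elementary facts repeatedly. First, let $R$ be a discrete valuation ring with fraction field $L$. Let $R'$ be a finite \'etale $R$-algebra whose maximal ideals $\mathfrak m_i$ have residue degrees $d_i$. Then
\begin{equation}\label{ordnorm}
\ord_R N(z)=\sum_i d_i\ord_{\mathfrak m_i}(z)\qquad\text{for }z\in(R'\otimes_RL)^*.
\end{equation}
Second, if $x$ is a scheme point of a variety $V$, every finite extension of $\kappa(x)$ is the fiber over $x$ of a finite \'etale cover of an open neighborhood of $x$. To see this, lift the minimal polynomial of a primitive element. Third, if a dense open subset $S_x\subset\overline{\{x\}}$ is given for every scheme point $x\in V$, then finitely many of the $S_x$ cover $V$, by Noetherian induction.

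\subsection{Two acyclicity statements}

The first statement iterates the splitting module construction of \cite{AT}.

\begin{lemma}\label{acyclic}
There is a filtered union $\cE_\infty$ of monomial modules such that $H^q(X,\eta_*\cE_\infty)=0$ for all $q\geq1$.
\end{lemma}

\begin{proof}
Let $A$ be a discrete $\Pi$-module, $H\subset\Pi$ an open subgroup, and $c\in H^q(H,A)$ with $q\geq1$. For some open normal subgroup $N$ of $\Pi$ contained in $H$, the class $c$ is inflated from
\[
H^q(H/N,A^N)=\operatorname{Ext}^q_{\Z[\Pi/N]}\big(\Z[\Pi/H],A^N\big).
\]
Choose a resolution $P_\bullet\to\Z[\Pi/H]$ by finitely generated free $\Z[\Pi/N]$-modules. Then $c$ is represented by a map to $A^N$ from $\Omega=\operatorname{im}(P_q\to P_{q-1})$. It vanishes in the cohomology of the pushout $A'=A\oplus_\Omega P_{q-1}$. The quotient $A'/A=P_{q-1}/\Omega$ is torsion-free.

Start with $A=\overline F^*$, perform this construction for all $(H,q,c)$ simultaneously, and repeat countably many times. The union $\cE_\infty$ satisfies $H^q(H,\cE_\infty)=0$ for all open $H$ and all $q\geq1$. Since $\cE_\infty/\overline F^*$ is discrete and torsion-free, $\cE_\infty$ is a filtered union of monomial modules.

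The vanishing for all $H$ gives $R^q\eta_*\cE_\infty=0$ for $q\geq1$. Hence $H^q(X,\eta_*\cE_\infty)=H^q(\Pi,\cE_\infty)=0$.
\end{proof}

The second statement is the constant coefficient case of \cite[Theorem 1.1]{Bh}.

\begin{lemma}\label{finite}
Let $Z$ be an irreducible variety and let $j\geq1$. Every class in $H^j(Z,\Lambda)$ vanishes on the normalization of $Z$ in some finite extension of $\C(Z)$.
\end{lemma}

\begin{proof}
The normalization $Z^+$ of $Z$ in $\overline{\C(Z)}$ has strictly henselian local rings, so its \'etale and Zariski cohomology agree. It is irreducible, so $H^j(Z^+,\Lambda)=0$. This group is the colimit of the cohomology groups of the normalizations in finite extensions.
\end{proof}

\section{The annihilation theorems}

We prove the following more precise form of Theorem \ref{main}(1).

\subsection{Reduction to prime divisors}\label{reduction}

\begin{theorem}\label{precise}
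Let $\alpha\in H^i(X,\Lambda)$ with $i\geq2$. There is a torsor $U$ under an $F$-torus with the following property. If $f:Y\to X$ splits $U$, then $f^*\alpha=0$ when $i\geq3$, and $f^*\alpha$ is the class of a divisor when $i=2$.
\end{theorem}

Let $\cE$ be a monomial module or a filtered union of such modules, and put $\cA=\eta_*\cE$. The $m$-torsion of $\cE$ is $\mu_m$, and $\eta_*\mu_m=\mu_m$ because $X$ is normal. We therefore have an exact sequence
\begin{equation}\label{seqX}
0\longrightarrow\Lambda\longrightarrow\cA\xrightarrow{\ m\ }\cA\longrightarrow\cA/m\longrightarrow0.
\end{equation}
It defines a double connecting map $\partial:H^{i-2}(X,\cA/m)\to H^i(X,\Lambda)$.

\begin{lemma}\label{beta}
Let $\alpha\in H^i(X,\Lambda)$ with $i\geq2$. There are a monomial module $\cE$, a constructible subsheaf $\cG\subset\cA/m$, and a class $\beta\in H^{i-2}(X,\cG)$ with $\partial\beta=\alpha$.
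\end{lemma}

\begin{proof}
For $\cE_\infty$, the map $\partial$ is surjective, because $H^{i-1}(X,\cA)=H^i(X,\cA)=0$ by Lemma \ref{acyclic}. Both $\eta_*$ and \'etale cohomology commute with filtered colimits. Moreover, every sheaf of $\Lambda$-modules on $X$ is the filtered union of its constructible subsheaves.
\end{proof}

Now suppose that $f:Y\to X$ splits $U(\cE)$, and fix a point of $U(\cE)$ over $\C(Y)$. Let $\cK$ be the \'etale sheaf of invertible rational functions on $Y$. For $V\to X$ \'etale, the chosen point turns a section $t\in\cA(V)$ into an invertible rational function on $Y\times_XV$, which we also denote by $t$. This defines a map $f^*\cA\to\cK$. Hence the pullback of \eqref{seqX} maps to
\[
0\longrightarrow\Lambda\longrightarrow\cK\xrightarrow{\ m\ }\cK\longrightarrow\cK/m\longrightarrow0,
\]
by the identity on $\Lambda$. Let $\partial_Y$ be the double connecting map of this sequence.

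Since $Y$ is smooth and units are \'etale locally $m$th powers, orders of vanishing give an isomorphism
\[
\cK/m\simeq\bigoplus_E\nu_{E*}\Lambda.
\]
Here $E$ runs over the prime divisors of $Y$, and $\nu_E:\widetilde E\to Y$ is the normalization of $E$. Set $g_E=f\circ\nu_E$. By adjunction, the map $f^*\cG\to\cK/m$ has components
\[
w_E:g_E^*\cG\longrightarrow\Lambda.
\]
At a geometric generic point of $E$, the map $w_E$ sends the class of a section $t$ of $\cA$ to its order of vanishing modulo $m$. Naturality of connecting maps gives
\begin{equation}\label{formula}
f^*\alpha=\partial_Y\Big(\sum_E\beta_E\Big),\qquad\text{where}\quad\beta_E=w_{E*}\,g_E^*\beta\in H^{i-2}(\widetilde E,\Lambda).
\end{equation}
For $i=2$, the right side is the class of a divisor. This proves Theorem \ref{precise} in that degree.

\subsection{The residue field dichotomy}

For $i\geq3$, we enlarge $\cE$ so that every $\beta_E$ vanishes. The difficulty is that the divisors $E$ depend on the enlargement, and their images in $X$ are arbitrary.

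We will use the following observation. If $T$ is a normal irreducible variety, then $\Lambda_T$ is the direct image of its restriction to the generic point. So a map from any sheaf on $T$ to $\Lambda_T$ is the same as a map between the restrictions to the generic point.

\begin{proposition}\label{dichotomy}
Suppose that $m$ is a power of a prime $\ell$. Let $\cE$ be a monomial module, $\cG\subset\cA/m$ a constructible subsheaf, and $\beta\in H^j(X,\cG)$ with $j\geq1$. There is an enlargement $\cE'$ of $\cE$ with the following property. If the chosen $\C(Y)$-point of $U(\cE)$ lifts to $U(\cE')$, then $\beta_E=0$ for every prime divisor $E\subset Y$.
\end{proposition}

\begin{proof}
Fix a scheme point $x\in X$, with residue field $k$ and closure $Z$. We construct an enlargement $\cE_x$ and a dense open subset $S\subset Z$ such that the conclusion holds for $\cE_x$ and for all $E$ whose generic point maps to $S$. This suffices: finitely many of the sets $S$ cover $X$, and we can take a common enlargement of the corresponding $\cE_x$.

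\smallskip
\emph{Step 1: a first extension of $k$.}
Let $\bar x$ be a geometric point over $x$. The group $\cG_{\bar x}$ is finite. Choose a connected \'etale neighborhood $(V_1,x_1)$ of $\bar x$ and sections $t_1,\dots,t_r\in\cA(V_1)$ whose classes lie in $\cG(V_1)$ and generate $\cG_{\bar x}$. We may assume that $k_1=\kappa(x_1)$ is Galois over $k$ and that $\Gal(\bar k/k_1)$ acts trivially on $\cG_{\bar x}$.

Let $Z_1$ be the normalization of $Z$ in $k_1$. Each of the finitely many homomorphisms $w:\cG_{\bar x}\to\Lambda$ extends to a map $w:\cG|_{Z_1}\to\Lambda$. By Lemma \ref{finite}, after enlarging $k_1$ and refining $V_1$ accordingly, we have
\begin{equation}\label{killed}
w_*(\beta|_{Z_1})=0\quad\text{in }H^j(Z_1,\Lambda)\quad\text{for all }w.
\end{equation}

\smallskip
\emph{Step 2: a second extension of $k$.}
We claim that there is a finite Galois extension $k_2/k$, containing $k_1$, with the following property.
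\begin{itemize}
\item[$(*)$] If the image in $\Gal(k_1/k)$ of a subgroup $\Gamma\subset\Gal(k_2/k)$ has order divisible by $\ell$, then $\Gamma\cap\Gal(k_2/k_1)$ has order divisible by $m$.
\end{itemize}

Put $d=[k_1:k]$. Since $k$ contains $\C$, the group $\Gal(\bar k/k)$ is torsion-free by the Artin--Schreier theorem. The compact set
\[
\{\sigma^{md}:\sigma\in\Gal(\bar k/k),\ \sigma|_{k_1}\neq1\}
\]
therefore does not contain the identity. Choose $k_2$ so that $\Gal(\bar k/k_2)$ is disjoint from this set.

A subgroup $\Gamma$ as in $(*)$ contains an element $\sigma$ of $\ell$-power order that is nontrivial on $k_1$. Then $\sigma^d$ lies in $\Gamma\cap\Gal(k_2/k_1)$. Its order is a power of $\ell$ that does not divide $m$, so it is divisible by $m$. This proves the claim.

\smallskip
\emph{Step 3: the enlargement.}
After shrinking $V_1$, choose a connected finite \'etale cover $V_2\to V_1$ with fiber $\Spec k_2$ over $x_1$. By Lemma \ref{norm}, there is an enlargement $\cE_x$ in which each $t_a$ is the norm of a section $z_a\in(\eta_*\cE_x)(V_2)$.

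For a dense open subset $S\subset Z$, let $S_1$ and $S_2$ be its normalizations in $k_1$ and $k_2$. Choose $S$ so small that:
\begin{itemize}
\item $S_1$ and $S_2$ are finite \'etale Galois covers of $S$;
\item $x_1$ extends to an $X$-morphism $S_1\to V_1$, and $S_1\times_{V_1}V_2\simeq S_2$;
\item $\cG|_{S_1}$ is constant and is generated by the classes of the $t_a$.
\end{itemize}

\smallskip
\emph{Step 4: the two cases.}
Suppose that the chosen point lifts to $U(\cE_x)$. Let $E\subset Y$ be a prime divisor whose generic point maps to $S$, and put $\kappa=\C(E)$. Choose a point of $S_2\times_S\Spec\kappa$, with residue field $\kappa_2$. Let $\kappa_1$ be the residue field of its image in $S_1\times_S\Spec\kappa$. Then $\Gamma=\Gal(\kappa_2/\kappa)$ is a subgroup of $\Gal(k_2/k)$. Its image in $\Gal(k_1/k)$ is $\Gal(\kappa_1/\kappa)$, and $\Gamma\cap\Gal(k_2/k_1)=\Gal(\kappa_2/\kappa_1)$.

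Assume first that $\ell$ does not divide $[\kappa_1:\kappa]$. Let $E_1$ be the normalization of $E$ in $\kappa_1$. As $Z_1\to Z$ is finite and $E_1$ is normal, the map $\Spec\kappa_1\to S_1$ extends to a morphism $E_1\to Z_1$. Since $\cG|_{S_1}$ is constant, the pullback of $w_E$ agrees at the generic point of $E_1$ with the pullback of some $w:\cG|_{Z_1}\to\Lambda$. Hence the two maps agree on all of $E_1$, and \eqref{killed} shows that $\beta_E$ vanishes on $E_1$. But $\widetilde E$ is the quotient of $E_1$ by a group of order prime to $\ell$. Thus $\Lambda_{\widetilde E}$ is a direct summand of the direct image of $\Lambda_{E_1}$, and $\beta_E=0$.

Assume now that $\ell$ divides $[\kappa_1:\kappa]$. By $(*)$, $m$ divides $[\kappa_2:\kappa_1]$. Let $e$ be the image of $\Spec\kappa_1$ in $Y\times_XV_1$. Its local ring is a discrete valuation ring, unramified over the local ring of $Y$ along $E$. Consider the fiber over $e$ of
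\[
Y\times_XV_2\longrightarrow Y\times_XV_1.
\]
After extension of scalars to $\kappa_1$, it becomes $S_2\times_{S_1}\Spec\kappa_1$, all of whose points have degree $[\kappa_2:\kappa_1]$. Therefore every point of this fiber has degree divisible by $m$. Since $t_a$ is the norm of $z_a$, formula \eqref{ordnorm} gives $\ord_e(t_a)\equiv0\pmod m$ for all $a$. So $w_E$ vanishes at the generic point of $\widetilde E$, hence everywhere, and again $\beta_E=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
We may assume $i\geq3$. By primary decomposition and products of torsors, we may also assume that $m$ is a prime power. Choose $\cE$, $\cG$ and $\beta$ by Lemma \ref{beta}, and then $\cE'$ by Proposition \ref{dichotomy}. Formula \eqref{formula} shows that $U=U(\cE')$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{sections}]
The group $H^*(X,\Lambda)$ is finite. So (1) follows from Theorem \ref{precise} by taking a product of torsors.

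For an RC cover, Theorem \ref{burke}(1) and proper base change give $f_*\Lambda=\Lambda$ and $R^1f_*\Lambda=0$. The Leray spectral sequence gives (2).

Finally, the closure of a rational section over a subvariety $V$ is a cycle on $Y$ with pushforward $[V]$. If $\dim V\geq2$ and $f$ is as in (1), then $f_*$ vanishes on $H_{2\dim V}(Y,\Lambda)$ by duality. Hence $[V]=0$ in $H_*(X,\Lambda)$.
\end{proof}

\begin{remark}[\bf Higher Brauer classes]
For $j\geq2$, the group $H^j_{\text{\'et}}(X,\Gm)$ is torsion. By the Kummer sequence, each of its elements comes from $H^j(X,\mu_m)$ for some $m$. Divisor classes map to zero in the Brauer group. So Theorem \ref{precise} splits all of these elements.
\end{remark}

\subsection{Divisibility of cycles}

We now prove Theorem \ref{cycles}(1). The simplest example is the conic bundle $z^2=xu^2+yv^2$ over the $(x,y)$-plane. Its total space is smooth and its fiber over the origin is a double line. Extending it over $\mathbb P^2$ makes the class of a point divisible by two.

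We need two facts from intersection theory \cite{Fu}. First, let $y$ be a cycle class of positive codimension on a smooth variety. Its pullback to a log resolution of its support has the form
\begin{equation}\label{gysin}
\sum_D i_{D*}y_D,
\end{equation}
where the $i_D$ are inclusions of smooth prime divisors.

Second, let $f:Y\to X$ be a dominant morphism of smooth connected varieties, $D\subset X$ a smooth divisor, and $f^*D=\sum a_EE$. Then
\begin{equation}\label{pull}
f^*i_{D*}y_D=\sum_E a_E\,j_{E*}\big(y_D|_{\widehat E}\big),
\end{equation}
where $j_E:\widehat E\to Y$ is a resolution of $E$.

The next lemma is a version of the covering trick of Bloch and Gieseker \cite{BG}.

\begin{lemma}\label{alteration}
Let $D$ be a smooth connected variety and let $y\in CH^q(D)$ with $q\geq1$. Then $y$ becomes divisible by $m$ on some alteration $D'\to D$ with $D'$ smooth.
\end{lemma}

\begin{proof}
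We may assume that $y$ has the form \eqref{gysin}. Adjoin to $\C(D)$ the $m$th roots of local equations of the divisors that occur, on a finite open cover. Then normalize and resolve. All multiplicities in \eqref{pull} are now divisible by $m$.
\end{proof}

\begin{lemma}\label{index}
Let $D\subset X$ be a prime divisor and let $D'\to D$ be a surjective morphism of varieties. There is a torsor $U$ under an $F$-torus with the following property. Suppose that $f:Y\to X$ splits $U$, and write $f^*D=\sum a_EE$. Then each $a_E$ is an integral linear combination of degrees of finite extensions of $\C(E)$ over which the map $\Spec\C(E)\to D$ lifts to $D'$.
\end{lemma}

\begin{proof}
Let $x\in D$ be a scheme point, and let $k_1$ be the residue field of a closed point of the fiber $D'_x$. Choose an open neighborhood $V\subset X$ of $x$, an equation $t$ for $D$ on $V$, and a finite \'etale cover $V_1\to V$ with fiber $\Spec k_1$ over $x$. For a small dense open subset $S_x$ of $\overline{\{x\}}\cap V$, there is a $D$-morphism $V_1\times_VS_x\to D'$. Let $U_x$ be the torsor defined by
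\[
N_{\C(V_1)/F}(z)=t.
\]

Suppose that $Y$ splits $U_x$ and that the generic point of $E$ maps to $S_x$. By \eqref{ordnorm}, $a_E=\ord_E(t)$ is a combination of the degrees of the points of $V_1\times_V\Spec\C(E)$. Each of these points maps to $D'$. To conclude, cover $D$ by finitely many $S_x$ and take the product of the corresponding $U_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cycles}(1)]
Let $y\in CH^p(X)$ with $p\geq2$. After a birational modification of $X$, we may assume that $y$ has the form \eqref{gysin}, with $y_D\in CH^{p-1}(D)$. Since $p-1\geq1$, Lemma \ref{alteration} gives alterations $D'\to D$ on which the $y_D$ are divisible by $m$. Let $f:Y\to X$ be a toric cover splitting the torsors of Lemma \ref{index} for all the $D'\to D$.

Fix a component $E$ of $f^*D$. An extension of $\C(E)$ of degree $d$ as in Lemma \ref{index} gives a smooth alteration of $\widehat E$ of degree $d$ that maps to $D'$. Pulling $y_D$ back to it and pushing forward shows that $d\cdot y_D|_{\widehat E}$ is divisible by $m$. Hence $a_E\cdot y_D|_{\widehat E}$ is divisible by $m$. By \eqref{pull}, so is $f^*y$.
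\end{proof}

\section{Applications}

\subsection{Integral Hodge classes}

\begin{proof}[Proof of Theorem \ref{hodge}]
Assume (2). Let $A$ be an ample divisor on $Y$ and put $r=\dim Y-\dim X$. Then $f_*(f^*h\cdot A^r)$ is algebraic and is a positive multiple of $h$.

Conversely, suppose that $Nh=\cl(y)$ with $N\geq1$. If $p\leq1$, then $h$ is already algebraic by the Lefschetz theorem on $(1,1)$-classes. So let $p\geq2$. By Theorem \ref{cycles}(1), there is a toric cover $f_1:Y_1\to X$ with $f_1^*y=Ny_1$ for some $y_1\in CH^p(Y_1)$. The class
\[
f_1^*h-\cl(y_1)\in H^{2p}(Y_1,\Z)
\]
is killed by $N$, so it is the Bockstein of a class $\gamma\in H^{2p-1}(Y_1,\Z/N)$. Since $2p-1\geq3$, Theorem \ref{main} gives a toric cover $f_2:Y\to Y_1$ with $f_2^*\gamma=0$. Then $f_2^*f_1^*h=\cl(f_2^*y_1)$.
\end{proof}

In contrast with cohomology, $K$-theory cannot be annihilated. The relevant form of the integral Hodge conjecture was studied by Perry \cite{Pe}. It asks whether every topological $K$-class whose Chern character is a Hodge class comes from $K_0(X)$. It fails for Koll\'ar's threefolds.

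\begin{proposition}\label{K}
Let $f:Y\to X$ be an RC cover of a smooth projective variety. Then $f^*$ is split injective on $K_0$, on $K^0_{\mathrm{top}}$, and on the cokernel of $K_0\to K^0_{\mathrm{top}}$. If the $K$-theoretic integral Hodge conjecture fails for $X$, then the usual integral Hodge conjecture fails for $Y$ in some degree.
\end{proposition}

\begin{proof}
We have $Rf_*\cO_Y\simeq\cO_X$ by \cite[Theorem 7.1]{Ko1}, and the algebraic and topological pushforwards are compatible \cite{BFM}. The projection formula gives $f_*f^*=\mathrm{id}$ on all three groups. In particular, a failure of the $K$-theoretic conjecture on $X$ persists on $Y$.

It remains to recall that the usual conjecture in all degrees implies the $K$-theoretic one; compare \cite{Pe}. Consider a class of skeletal filtration $2p$ with Hodge Chern character. Its leading term is represented by an integral Hodge class. If this class is $\sum n_i\cl(W_i)$, then subtracting $\sum n_i[\cO_{W_i}]$ raises the filtration \cite{AH}. We conclude by descending induction on $p$.
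\end{proof}

\subsection{Motivic cohomology}

Call a contravariant functor from smooth varieties to abelian groups \emph{effaceable} if each of its elements, on each smooth connected variety, vanishes on a composition of toric covers. Subquotients and extensions of effaceable functors are effaceable, and an effaceable RC-invariant functor is zero. The results so far therefore give the following.

\begin{corollary}
The functors $H^i(-,\Z/m)$ for $i\geq3$ and $CH^p(-)/m$ for $p\geq2$ have no nonzero RC-invariant subquotients.
\end{corollary}

Let $\cH^q$ be the Zariski sheaf associated with $H^q(-,\Lambda)$. We use the following results on a smooth variety $T$.
\begin{itemize}
\item A section of $\cH^q$ that vanishes at the generic points is zero, and $H^a_{\mathrm{Zar}}(T,\cH^q)=0$ for $a>q$ \cite{BO}.
\item The stalks of $\cH^q$ are generated by symbols $(u_1,\dots,u_q)$ of units \cite{Vo,Ke}.
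\end{itemize}

The next lemma allows a subvariety $T\subset X$, which will be needed in \S\ref{secweights}.

\begin{lemma}\label{zariski}
Let $T\subset X$ be a smooth closed subvariety, and let $c\in H^a_{\mathrm{Zar}}(T,\cH^q)$ with $q\geq2$. There is a torsor $U$ under an $F$-torus with the following property. If $Y$ splits $U$, then $c$ vanishes on every smooth variety $S$ mapping to $Y\times_XT$.
\end{lemma}

\begin{proof}
Zariski cohomology commutes with filtered colimits, and units on $T$ extend locally to units on $X$. So $c$ comes from a subsheaf $\mathcal F\subset\cH^q_T$ generated by the restrictions of finitely many symbols $(u_{j1},\dots,u_{jq})$, where the $u_{jb}$ are units on open subsets $V_j\subset X$.

Let $U$ be the product of the torsors expressing that $u_{j2}$ is a norm from $F[s]/(s^m-u_{j1})$. If $f:Y\to X$ splits $U$, then $(u_{j1},u_{j2})$ vanishes in $H^2(\C(Y),\Lambda)$. It is therefore zero as a section of $\cH^2$ over $f^{-1}(V_j)$. Consequently, the map from the inverse image of $\mathcal F$ to $\cH^q_S$ is zero.
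\end{proof}

Taking $T=X$, we see that $H^a_{\mathrm{Zar}}(-,\cH^q)$ is effaceable for $q\geq2$. By passage to the colimit, the same holds with $\Q/\Z$-coefficients.

\begin{proof}[Proof of Theorem \ref{cycles}(2) and (3)]
Let $\epsilon$ be the map from the \'etale site to the Zariski site. The Beilinson--Lichtenbaum theorem \cite{Vo} says that
\[
\Z/m(q)\simeq\tau_{\leq q}R\epsilon_*\mu_m^{\otimes q}
\]
on smooth varieties.

The $m$-torsion of $CH^p$ is a quotient of $H^{2p-1}(-,\Z/m(p))$. This functor has a finite filtration by subquotients of $H^a_{\mathrm{Zar}}(-,\cH^b)$ with $a+b=2p-1$ and $a\leq b$. For $p\geq2$, these conditions force $b\geq2$. This proves (2).

The map $\Z(q)\to R\epsilon_*\epsilon^*\Z(q)$ is a rational equivalence. By the same theorem, its cone is
\[
\big(\tau_{\geq q+1}R\epsilon_*\Q/\Z(q)\big)[-1].
\]
For $q\geq1$, each cohomology functor of this cone has a finite filtration with effaceable graded pieces. This proves (3).
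\end{proof}

\subsection{Weights of fibers}\label{secweights}

We recall the weight filtration of Gillet and Soul\'e \cite{GS}. A projective variety $Z$ has a hyperenvelope $Z_\bullet\to Z$ with smooth projective terms. It gives a spectral sequence
\[
E_1^{a,q}=H^q(Z_a,\Lambda)\Longrightarrow H^{a+q}(Z,\Lambda),
\]
which is independent of choices from $E_2$ onward. The induced filtration $W$ has graded pieces $\operatorname{gr}^W_qH^{a+q}=E_\infty^{a,q}$. Given $Z_\bullet$, every morphism $Z'\to Z$ of projective varieties lifts to a morphism $Z'_\bullet\to Z_\bullet$ from some smooth hyperenvelope of $Z'$. For an snc divisor, one can use the \v Cech nerve of the disjoint union of its components. The terms of this nerve are disjoint unions of strata.

\begin{lemma}\label{smoothtest}
Let $Z\subset X$ be a closed subvariety and let $\alpha\in H^i(Z,\Lambda)$ with $i\geq3$. There is a composition $f:Y\to X$ of toric covers such that $\alpha$ vanishes on every smooth variety $S$ mapping to $f^{-1}(Z)$.
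\end{lemma}

\begin{proof}
For a smooth variety $S$, let $L^\bullet$ be the filtration on $H^i(S,\Lambda)$ given by the Leray spectral sequence of $\epsilon$. It is functorial, $L^{i+1}=0$, and $L^a/L^{a+1}$ is a subquotient of $H^a_{\mathrm{Zar}}(S,\cH^{i-a})$. We show by induction on $a$ that $f$ can be chosen so that $\alpha|_S\in L^a$ for all $S$. The case $a=0$ is trivial.

Suppose that $f$ works for $a$. If $i-a\leq1$, then $a>i-a$, so $L^a=L^{a+1}$ and we are done. Assume $i-a\geq2$. Projective birational morphisms of smooth varieties are toric covers. So we may assume that $f^{-1}(Z)$ is a union of smooth closed subvarieties $T_1,\dots,T_r$.

Represent the class of $\alpha|_{T_j}$ in $L^a/L^{a+1}$ by an element $c_j\in H^a_{\mathrm{Zar}}(T_j,\cH^{i-a})$. Apply Lemma \ref{zariski} to each $c_j$, and take a toric cover of $Y$ that splits all the resulting torsors. A smooth connected variety $S$ mapping to the new preimage of $Z$ maps into some $T_j$. Since $c_j$ vanishes on $S$, we get $\alpha|_S\in L^{a+1}$.
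\end{proof}

\begin{proof}[Proof of Theorem \ref{weights}]
It is enough to find a composition of toric covers for which $f^*$ maps $W_q$ into $W_{q-1}$ for all $q\geq3$. Repeating this $2\dim Z$ times proves the theorem.

After a birational modification, we may assume that $Z$ is an snc divisor or that $Z=X$. Let $Z_\bullet$ be the \v Cech nerve of its components. The conclusion of Lemma \ref{smoothtest} persists under further covers. We may therefore apply the lemma successively to the finitely many classes of degree at least three on the strata of $Z$. Let $f$ be the resulting cover.

Choose a smooth hyperenvelope $Z'_\bullet$ of $f^{-1}(Z)$ mapping to $Z_\bullet$. By construction, $H^q(Z_a,\Lambda)\to H^q(Z'_a,\Lambda)$ is zero for all $a$ and all $q\geq3$. Hence $f^*$ is zero on $\operatorname{gr}^W_q$ for $q\geq3$.
\end{proof}

\begin{remark}[\bf Sharpness]
For $m>1$, one cannot replace $W_2$ by $W_1$. If $Z$ is a smooth curve, every RC cover has a section over $Z$ \cite{GHMS}. So the pullback of the class of a point of $Z$ does not lie in $W_1$.
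\end{remark}

\subsection{Singularities of klt type}

The last application uses that toric varieties are log Fano. We pass to a relative minimal model and take a relative cone.

\begin{proof}[Proof of Corollary \ref{klt}]
Let $U$ be a torsor of positive dimension that satisfies Theorem \ref{precise} for all classes of degree at least three. Let $P$ be a smooth projective equivariant compactification of $U$, with boundary $B$. Then $K_P+B\sim_\Q0$, and $B$ is the support of an effective ample divisor $A$ defined over $F$. For small $\delta>0$ and general $A'\sim_\Q A$, the pair $(P,B-\delta A+\delta A')$ is klt. Its boundary is big and its log canonical class is $\Q$-linearly trivial.

Extend this pair over $X$ and take a log resolution $Y$. Give the exceptional divisors coefficients slightly less than one. We obtain a klt pair $(Y,\Delta)$ such that $\Delta$ is big over $X$ and $K_Y+\Delta$ has Iitaka dimension zero on the generic fiber.

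By \cite[Theorem 1.2 and Corollary 3.9.2]{BCHM}, this pair has a good minimal model $(Y',\Delta')$ over $X$. Its log canonical class defines a contraction $g:Y'\to X'$, with $X'\to X$ birational and $K_{Y'}+\Delta'\sim_{\Q,g}0$. As $\Delta'$ is $g$-big, a small perturbation gives a klt pair $(Y',\Delta'')$ with $-(K_{Y'}+\Delta'')$ ample over $X'$.

Choose a $g$-ample line bundle $M$. Let $\rho:Q=\mathbb P_{Y'}(\cO\oplus M)\to Y'$ be the projection, and let $Y_0\subset Q$ be the section with normal bundle $M^{-1}$. Let $Q\to C$ be the map to the relative projective cone over $X'$. It is an isomorphism away from $Y_0$, and it contracts $Y_0\simeq Y'$ to $X'$ by $g$. For small $\delta>0$, the pair
\[
\big(Q,\ \rho^*\Delta''+(1-\delta)Y_0\big)
\]
is klt. The negative of its log canonical class restricts on $Y_0$ to $-(K_{Y'}+\Delta'')-\delta M$, so it is ample over $C$. Add a general effective $\Q$-divisor in this relative class and push forward to $C$. This gives a klt pair on $C$.

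Let $\pi:C\to X$ be the natural map. Its restriction to $X'\subset C$ is birational. A resolution of $X'$ has degree one over $X$, so $\pi^*$ is injective on $H^*(X,\Lambda)$. On the other hand, $\C(C)$ contains $F(U)$, so every resolution of $C$ splits $U$. Theorem \ref{precise} completes the proof.
\end{proof}

\end{document}
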